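\documentclass[reqno]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\frH{{\mathfrak H}}
\def\frG{{\mathfrak G}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cQ{{\mathcal Q}}
\def\1{{\bf 1}}
\def\eps{\varepsilon}
\def\vphi{\varphi}
\def\Re{\operatorname{Re}}
\def\bra{\langle}
\def\ket{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Quantum friction in an ideal Bose gas]
{A heavy quantum tracer particle in an ideal Bose gas comes to rest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
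A heavy non-relativistic quantum particle is coupled linearly to the quantized excitations of an ideal Bose--Einstein condensate in $\R^3$. We prove that it is stopped by friction. For every state below an explicit energy, the mean velocity tends to zero, and the distance traveled by time $t$ is $O(t^{2/3})$. The result holds as $t\to\infty$ at fixed mass and density, without infrared cutoff, and without passing to a mean field, kinetic or weak coupling limit. It is a quantum counterpart of the friction theorem of Fr\"ohlich, Gang and Soffer. The proof is a multiscale expansion in histories of the particle.
\end{abstract}

\maketitle

\section{Introduction of the model}

The subject of this paper is the long time motion of a quantum particle through an ideal Bose gas of positive density at zero temperature. The particle has mass $M$ and position $X\in\R^3$. The atoms have mass one. Those outside the condensate are described by the symmetric Fock space $\cF$ over $L^2(\R^3,dk)$, with vacuum $\Omega$ and with creation and annihilation operators $a_k^+$, $a_k$. The state space is
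\[
 \frH=L^2(\R^3_X)\otimes\cF\,.
\]
We write $a(f)=\int\overline{f(k)}a_k\,dk$, $\phi(f)=a(f)+a^+(f)$, and
\[
 \omega(k)=\tfrac12k^2\,,\qquad H_b=\int\omega(k)a_k^+a_k\,dk\,.
\]
Let $w\in L^1\cap L^2(\R^3)$ be the real interaction potential between the tracer and an atom, and let $\rho>0$ be the density of the condensate. Put $v=\sqrt\rho\,\widehat w$ and $v_X(k)=e^{-ik\cdot X}v(k)$, where the Fourier transform is unitary. The Hamiltonian is
\begin{equation}\label{eq-H}
 H=H_p+K\,,\qquad H_p=-\frac{\Delta_X}{2M}\,,\qquad
 K=H_b+\phi(v_X)+\|\omega^{-1/2}v\|_{L^2}^2\,.
\end{equation}
The constant is chosen so that $K\geq0$. Since $v,\omega^{-1/2}v\in L^2$, the operator $H$ is selfadjoint on $D(H_p)\cap D(H_b)$. The velocity operator is $\dot X=-\frac iM\nabla_X$, and we write $\Psi_t=e^{-itH}\Psi$.

Up to a constant, \eqref{eq-H} is obtained from the Hamiltonian of Chen and Soffer \cite{chso}, with vanishing pair interaction, by expanding around a homogeneous condensate and keeping the part of the coupling which is linear in the excitations. It is the Bogoliubov--Fr\"ohlich Hamiltonian with zero speed of sound. For the derivation of that Hamiltonian from an interacting gas, see \cite{lps}. The mean field scaling of \cite{chso} corresponds to $M=\rho=N$, and the classical equations associated with $N\to\infty$ are
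\begin{equation}\label{eq-cl}
 \ddot X=2\int\nabla w(x-X)\Re\beta(x)\,dx\,,\qquad
 i\partial_t\beta=-\tfrac12\Delta\beta+w(\cdot-X)\,.
\end{equation}
We now describe our result and the two main parts of its proof.

\subsection{The tracer particle comes to rest}

\begin{theorem}\label{thm-main}
There is a universal constant $C_0$ with the following property. Let $M\geq C_0$, and let $V>0$ be such that
\begin{equation}\label{eq-hyp}
 \rho\,|\widehat w(k)|^2\geq C_0V\qquad\text{for all }|k|\leq C_0V\,.
\end{equation}
Then there is $C_*<\infty$ such that every $\Psi\in\operatorname{Ran}\1(H\leq\frac12MV^2)$ satisfies
\begin{equation}\label{eq-main}
 \lim_{t\to\infty}\big\|\1(|X|\geq C_*t^{2/3})\,\Psi_t\big\|=0\,,
\end{equation}
and
\begin{equation}\label{eq-vel}
 \lim_{t\to\infty}\frac1t\int_0^t\bra\Psi_s,\dot X\Psi_s\ket\,ds=0\,.
\end{equation}
\end{theorem}

No regularity, localization, or bound on the number of excitations is required of $\Psi$. The hypothesis covers two regimes.

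\begin{remark}[Fixed density]
Let $\rho>0$ be arbitrary and $\int w\neq0$. Then \eqref{eq-hyp} holds for some $V>0$ independent of $M$. One has $\inf\operatorname{spec}H\to0$ as $M\to\infty$, whereas the admissible energy grows linearly in $M$.
\end{remark}

\begin{remark}[Mean field scaling]
Let $M=\rho=N$, and assume that $\widehat w$ has no zeros. Then the theorem applies to every speed $V$ once $N\geq N_0(V,w)$. For example, a bare particle $\Psi=e^{iNu\cdot X}\psi(X)\otimes\Omega$ with $\psi\in H^2$ satisfies $\|(H-N\cE)\Psi\|=O(\sqrt N)$, where $\cE=\frac12u^2+\|\omega^{-1/2}\widehat w\|^2$. Whatever its initial velocity $u$, it is stopped with probability $1-O(1/N)$.
\end{remark}

Fr\"ohlich, Gang and Soffer introduced \eqref{eq-cl} as a Hamiltonian model of friction \cite{fgs1}. They proved in \cite{fgs2} that for small data the classical particle comes to rest. Related classical results are in \cite{egga,frga,leger}. The mean field approximations in \cite{dfpp,chso} connect equations of this type to quantum dynamics for finite times. They say nothing about $t\to\infty$ at fixed $N$.

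For quantum friction at zero temperature, the results we know concern the instability of moving states at weak coupling. De Roeck, Fr\"ohlich and Pizzo \cite{dfp} exclude regular embedded mass shells in the Cherenkov regime. De Bi\`evre, Faupin and Schubnel \cite{dfs} and Duerinckx and Shirley \cite{dush} study related models. In the opposite direction, a slow particle in an interacting gas forms a stable polaron \cite{hila}. We are not aware of an earlier proof that a quantum particle is stopped by a quantized Bose gas.

The problem is not perturbative, however small $w$ may be. At speed $u$, the particle emits atoms of momentum $|k|\sim u$, and the dimensionless coupling at that scale is $\rho|\widehat w(0)|^2/u$. It diverges as the particle slows down. Our proof exploits this divergence. The exponent $\frac23$ is the one suggested by the energy balance $u^3t\lesssim1$. We do not claim that it is optimal, and we do not obtain the faster decay known for regular classical data. Light particles, speeds beyond \eqref{eq-hyp}, and the quadratic part of the coupling are not treated.

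\subsection{Radiation along a prescribed trajectory}

In Section \ref{sec-rad} we study a point source moving along a path $\xi$. We show that a piece of the path with
\begin{equation}\label{eq-passage0}
 |\xi(t')-\xi(t)|^2\geq\tfrac{10}3|t'-t|
\end{equation}
either contains three much smaller pieces of the same kind, or emits radiation which no earlier or later motion can cancel. In the second case the radiation is detected by one of finitely many rescaled solutions of the free Schr\"odinger equation. We call this solution a witness.

\subsection{Expansion in histories}

In Sections \ref{sec-hist}--\ref{sec-rest} we write the evolution as a sum over discrete histories of the particle. A history which travels much farther than $t^{2/3}$ has many witnesses or many kinematically improbable jumps. By conjugating with the exponential of a field operator, we show that such histories have a very small amplitude between states of bounded energy.

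The projections which define a history heat the particle and destroy the bound on its velocity. An energy cutoff would restore this bound, but is incompatible with the exponential field weight. We therefore treat time as a coordinate $s$, and cut off the operator $i\partial_s-K$ in place of $H$. This cutoff acts trivially on the true solution, controls the kinetic energy, and changes in an explicit way under the field weight. The corresponding estimates are proved in Section \ref{sec-est}.

Several ingredients have well known origins. Time is used as a coordinate as in Howland \cite{how}, and the exponential weights are of Combes--Thomas type \cite{coth}. The recursion in which one bad event produces two smaller ones is modeled on the multiscale analysis of Fr\"ohlich and Spencer \cite{frsp}. The view of the field as a record of the path goes back to Feynman and Vernon \cite{feve}.

\section{Radiation emitted along a prescribed trajectory}\label{sec-rad}

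A \emph{test wave} is a function
\begin{equation}\label{eq-wave}
 \Gamma(t,x)=\Re\int F(k)\,e^{i(k\cdot x-t\omega(k))}\,dk\,,\qquad F\in C_c^\infty(\R^3\setminus\{0\})\,.
\end{equation}
By the dispersive estimate, $\sup_x|\Gamma(t,x)|\leq C\bra t\ket^{-3/2}$. For $r>0$ let
\[
 k_r(t,x)=(2\pi)^{-3/2}\int e^{-(r+it)\omega+ik\cdot x}dk=(r+it)^{-3/2}e^{-x^2/2(r+it)}\,.
\]
For a continuous path $\xi$ on a compact interval $I$, and a subinterval $J$, define
\[
 \vphi(t,t')=\frac{|\xi(t)-\xi(t')|^2}{2|t-t'|}\,,\qquad
 Q_J(r)=\Re\iint_{J\times J}k_r\big(t-t',\xi(t)-\xi(t')\big)\,dt\,dt'\,.
\]
The Fourier representation shows that $Q_J\geq0$. It measures the number of atoms excited during $J$. Motion outside $J$ can cancel at most the amount
\begin{equation}\label{eq-eight}
 \int_J\int_{\R\setminus J}|t-t'|^{-3/2}dt'dt=8|J|^{1/2}\,.
\end{equation}

\begin{proposition}\label{prop-rad}
Assume that $I$ is a finite union of consecutive closed intervals $I_j$ with $\vphi\leq\frac53$ on each $I_j\times I_j$, and that $\vphi(t,t')\geq\frac53$ for some $t,t'\in I$. Then $Q_J(r)>8|J|^{1/2}$ for some $J\subset I$ and $r>0$.
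\end{proposition}

\begin{proof}
Suppose that $Q_J(r)\leq8|J|^{1/2}$ for all $J$ and $r$. We show that if $\vphi\leq\frac53$ on each of two adjacent intervals, then $\sup\vphi<\frac53$ on their union $I'$. Induction then contradicts the hypothesis. Note that $\vphi\leq\frac{10}3$ on $I'$ by the Cauchy--Schwarz inequality.

Write $\tau=|t-t'|$ and
\[
 d_r=\Re\big[k_r(\tau,\xi(t)-\xi(t'))-k_r(\tau,0)\big]\,,\qquad
 m_r=\vphi\tau|r+i\tau|^{-5/2}\,.
\]
Then $|d_r|\leq m_r$. Let $Q_J^0\geq0$ be the value of $Q_J$ for a constant path. Since $\int_\R k_r(t,0)dt=0$, \eqref{eq-eight} gives $Q^0_J(r)\to8|J|^{1/2}/\sqrt2$ as $r\to0$. Hence $\Delta_J(r)=\iint_{J\times J}d_r=Q_J-Q^0_J$ satisfies
\begin{equation}\label{eq-Delta}
 \Delta_J(r)\leq C\bra r\ket^{-3/2}\,,\qquad
 \limsup_{r\to0}\Delta_J(r)\leq8(1-2^{-1/2})|J|^{1/2}\,.
\end{equation}
For $0<b\leq\frac12$ and $\theta_b=\frac\pi2(\frac32-b)$, we have
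\begin{equation}\label{eq-Mellin}
 \int_0^\infty r^{b-1}d_r\,dr=\tau^{b-\frac32}\int_0^1(1-u)^{b-1}u^{\frac12-b}\,
 2\sin\frac{\vphi u}2\,\sin\Big(\theta_b-\frac{\vphi u}2\Big)du\,.
\end{equation}
To see this, replace $i\tau$ by $z>0$, substitute $u=z/(r+z)$, continue analytically to $z=i\tau$, and take real parts.

\medskip\noindent\emph{Step 1: Regularity.}
We claim that $\cE_b=\iint_{I'\times I'}\tau^{b-3/2}\vphi$ is finite for every $b>0$. Pairs $t,t'$ on opposite sides of the junction give a finite contribution. So we may work on one interval $J$ on which $\vphi\leq\frac53$. The claim is clear for $b>\frac12$.

Fix $b_0>0$, let $b\in[b_0,\frac12]$, and put
\[
 Z_b(a)=\int_a^\infty r^{b-1}\iint_{J\times J}m_r\;dr\,.
\]
We have $\int_0^\infty r^{b-1}m_rdr=c_b\vphi\tau^{b-3/2}$, so the claim is that $Z_b(0)<\infty$. The right side of \eqref{eq-Mellin} is at least $c\vphi\tau^{b-3/2}$. Therefore
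\[
 \int_a^\infty r^{b-1}d_r\,dr\geq c\int_a^\infty r^{b-1}m_r\,dr-Ca^bm_a\,,
\]
with $c,C>0$ depending only on $b_0$. Indeed, for $\tau\geq a$ the omitted integral over $(0,a)$ is $O(a^bm_a)$, and for $\tau\leq a$ both displayed integrals are $O(a^bm_a)$. Integrating over $J\times J$ and using \eqref{eq-Delta}, we find
\[
 \kappa Z_b(a)+aZ_b'(a)\leq C'
\]
for some $\kappa\in(0,1]$ depending only on $b_0$. Thus $a^\kappa(Z_b(a)-C'/\kappa)$ is nonincreasing. So either $Z_b$ is bounded, or $Z_b(a)\geq ca^{-\kappa}$ for small $a$. The second case is impossible if $Z_{b+\kappa/2}(0)<\infty$, because $Z_b(a)\leq a^{-\kappa/2}Z_{b+\kappa/2}(0)$. We reach $b_0$ in finitely many steps.

\medskip\noindent\emph{Step 2: An upper bound.}
Let $J\subset I'$. By Step 1 we may integrate \eqref{eq-Mellin} over $J\times J$ and interchange the integrals. For $b\leq\frac14$ the integrand on the right is nonnegative, as $\vphi\leq\frac{10}3$. Multiply by $b$ and let $b\to0$. Fatou's lemma and \eqref{eq-Delta} give
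\begin{equation}\label{eq-q}
 \iint_{J\times J}\tau^{-3/2}q(\vphi)\leq8(\sqrt2-1)|J|^{1/2}\,,\qquad
 q(\vphi)=1-\cos\vphi+\sin\vphi\,.
\end{equation}
We have $q'\geq1$ on $[0,\frac\pi2]$, $q\geq2$ on $[\frac\pi2,\pi]$, and $q\geq q(\frac{10}3)>1.79$ on $[\pi,\frac{10}3]$. Hence $q(\vphi)\geq\min(\vphi,\frac53)$ on $[0,\frac{10}3]$.

\medskip\noindent\emph{Step 3: A Sobolev inequality.}
We claim that for $J=[t_0,t_1]\subset I'$,
\begin{equation}\label{eq-Sob}
 \iint_{J\times J}\tau^{-3/2}\vphi\geq2\,\vphi(t_0,t_1)\,|J|^{1/2}\,.
\end{equation}
By scaling, take $J=[0,1]$. Put $t(u)=(1+e^{-u})^{-1}$ and $\zeta(u)=\xi(t(u))$. Under the substitution $t=t(u-y)$, $t'=t(u+y)$, with $y>0$ and $P=\cosh u+\cosh y$, we have $\tau=P^{-1}\sinh y$ and $dt\,dt'=\frac12P^{-2}du\,dy$. The left side of \eqref{eq-Sob} becomes
\[
 \frac12\int_0^\infty\frac{dy}{\sinh^{5/2}y}\int_\R P^{1/2}|\zeta(u+y)-\zeta(u-y)|^2du\,.
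\]
Now $\int(\zeta(u+y)-\zeta(u-y))du=2y(\xi(1)-\xi(0))$ and $\int P^{-1/2}du\leq\sqrt2\,\pi$. By Cauchy--Schwarz, the last display is at least $\vphi(0,1)$ times
\begin{align*}
 \frac4{\sqrt2\,\pi}\int_0^\infty\frac{y^2\,dy}{\sinh^{5/2}y}
 &\geq\frac4\pi\int_0^1z^{-1/2}\Big(1+\frac23z^2\Big)(1-z^2)^{3/2}dz\\
 &=\frac{70}{33\pi}\,{\rm B}\Big(\frac14,\frac52\Big)>2\,.
\end{align*}
Here we used $z=\tanh\frac y2$, the bound $y\geq2z+\frac23z^3$, and the value ${\rm B}(\frac14,\frac52)=2.996\ldots$ of the Beta function.

\medskip
Finally, suppose that $\vphi_*=\sup_{I'\times I'}\vphi\geq\frac53$. Then $q(\vphi)\geq\frac53\vphi/\vphi_*$. Combining \eqref{eq-q} and \eqref{eq-Sob}, and taking the supremum over $J$, gives $\frac{10}3\leq8(\sqrt2-1)=3.313\ldots$, which is false.
\end{proof}

We need a discrete and uniform version of this result. For $0<\delta\leq10^{-3}$, a \emph{$\delta$-skeleton} is a right continuous step function $\xi:[0,\tau]\to\R^3$, with nodes $0=t_0<\dots<t_p=\tau$ and values $\xi_i=\xi(t_i)$, such that:
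\begin{itemize}
\item $\tau\leq\frac3{10}$, $\xi_0=0$, $|\xi_p|=1$, and $|\xi_{i+1}-\xi_i|\leq2\delta$;
\item among the intervals $[t_i,t_j]$ with
\begin{equation}\label{eq-small}
 \delta\leq|\xi_j-\xi_i|\leq\tfrac1{32}\,,\qquad t_j-t_i\leq\tfrac3{10}|\xi_j-\xi_i|^2\,,
\end{equation}
no three have disjoint interiors.
\end{itemize}
A \emph{majorized wave} is a pair $(\Gamma,G)$, where $\Gamma$ is a test wave, $G$ is smooth with bounded derivatives, and $\sup_x|\Gamma(t,x)|\leq G(t)\leq C\bra t\ket^{-3/2}$.

\begin{lemma}\label{lm-wit}
There are $\delta\in(0,10^{-3}]$ and a finite set $\frG$ of majorized waves such that every $\delta$-skeleton has $\tau\geq10^{-4}$ and has a witness, that is, a pair $(\Gamma,G)\in\frG$ with
\begin{equation}\label{eq-wit}
 \int_0^\tau\big(\Gamma(t,\xi(t))+G(t)\big)dt>3+\int_\R G(t)\,dt\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $t_a$ be the smallest right endpoint of an interval \eqref{eq-small}. Let $t_b$ be the smallest right endpoint of such an interval starting at or after $t_a$. If there is none, take the value $\tau$. None of the sets $[0,t_a)$, $[t_a,t_b)$, $[t_b,\tau]$ contains an interval \eqref{eq-small}.

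Let $t<t'\leq t+10^{-4}$ lie in one of these sets. No two nodes in $[t,t']$ have values more than $\frac1{32}$ apart. Otherwise some pair would be at a distance in $[\frac1{32}-2\delta,\frac1{32}]$, and would satisfy \eqref{eq-small}. Consequently
\begin{equation}\label{eq-equi}
 |\xi(t')-\xi(t)|\leq3\delta+\big(\tfrac{10}3(t'-t)\big)^{1/2}.
\end{equation}
Since $|\xi_p|=1$, this forces $\tau\geq10^{-4}$.

Extend all paths to $[0,\frac3{10}]$ by their final values. By \eqref{eq-equi}, every sequence of skeletons with $\delta\to0$ has a subsequence along which $\tau$ converges and $\xi$ converges uniformly. The set of all such limits $(\tau,\xi)$ is compact. Each limit is continuous and satisfies the hypotheses of Proposition \ref{prop-rad}, with $\vphi(0,\tau)\geq\frac53$.

For such a limit, take $J$ and $r$ from the proposition, and set
\[
 \Gamma(t,x)=\Re\int_Jk_r(t-t',x-\xi(t'))dt'\,.
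\]
From $|k_r|\leq|t|^{-3/2}$ and \eqref{eq-eight},
\[
 \int_0^\tau\Gamma(t,\xi(t))dt-\int_{\R\setminus[0,\tau]}\sup_x|\Gamma(t,x)|dt\geq Q_J(r)-8|J|^{1/2}>0\,.
\]
This $\Gamma$ has the form \eqref{eq-wave} with a Schwartz function $F$. Removing the region $|k|\leq a$ by a smooth cutoff changes $\Gamma$ in $L^1_tL^\infty_x$ by at most $C\int a^3\bra a^2t\ket^{-3/2}dt=O(a)$. A cutoff at large $k$ is also harmless. So we may assume that $\Gamma$ is a test wave.

Choose $G$ close to $\sup_x|\Gamma|$ in $L^1$, and multiply both by a large constant. Then \eqref{eq-wit} holds in a neighborhood of $(\tau,\xi)$. Finitely many such neighborhoods cover the set of limits, and hence all $\delta$-skeletons if $\delta$ is small.
\end{proof}

We fix $\delta$ and $\frG$ from now on, and we fix $\gamma\in(0,\frac15]$ with $\delta^\gamma\geq\frac34$. These data are universal.

\section{Expansion of the dynamics in histories}\label{sec-hist}

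\subsection{Normalization}

Let $\nu>0$ be a small universal constant, to be chosen last, and put $C_0=\nu^{-3}$. A dilation transforms $H$ into $\lambda^2$ times the Hamiltonian with the same mass and with form factor $\lambda^{-1/2}v(\lambda k)$. Taking $\lambda=V/\nu$, we may assume that
\begin{equation}\label{eq-norm}
 M\geq\nu^{-3}\,,\qquad E=\tfrac12M\nu^2\,,\qquad|v(k)|\geq1\ \text{ for }|k|\leq1\,,
\end{equation}
and that $\Psi=\1(H\leq E)\Psi$ is a unit vector. Below, $C$ and $c$ may depend on $\delta$, $\gamma$ and $\frG$, but not on $\nu$, $M$ or $v$. We set $C_E=\|H_b^{1/2}\1(H\leq E)\|<\infty$.

\subsection{A contraction semigroup on space-time}

On $L^2(\R_s;\frH)$, consider the selfadjoint operators
\[
 \cD=e^{-isH}(-i\partial_s)e^{isH}\,,\qquad A=e^{-isK}(i\partial_s)e^{isK}\,.
\]
On their common core $\cC=H^1(\R;\frH)\cap L^2(\R;D(H))$, we have
\[
 \cD=H-i\partial_s\,,\qquad A=i\partial_s-K\,,\qquad \cD+A=H_p\,.
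\]
Let $j$ vanish on $(-\infty,E+1]$, and let $j''(E+1+\cdot)$ be a fixed smooth probability density, supported in $[0,1]$, whose Fourier transform is $O(e^{-|s|^{3/4}})$. Then $j(A)\geq0$ and $j(A)\geq A-E-2$.

Let $\cL$ be the m-sectorial operator associated with the closure of the form
\begin{equation}\label{eq-form}
 \bra\Phi',i\cD\Phi\ket+\nu\bra\cD\Phi',\cD\Phi\ket+\nu\bra\Phi',j(A)\Phi\ket\,,\qquad\Phi,\Phi'\in\cC\,.
\end{equation}
We denote its form domain by $\cQ$, and define the contraction $\cB=e^{-\cL}$.

Let $\widehat\eta\in C_c^\infty(-1,1)$. The function $e^{is(E+1)}e^{isK}\eta(s)\Psi_s$ belongs to the Hardy space of the upper half plane, because $K\geq0$ and $\Psi$ has energy at most $E$. Hence $j(A)(\eta\Psi_s)=0$. Also $i\cD(\eta\Psi_s)=\eta'\Psi_s$. It follows that
\[
 e^{-t\cL}(\eta\Psi_s)=(e^{t\nu\partial^2}\eta)(s-t)\,\Psi_s\,.
\]
Fix such an $\eta$ with $\|\eta\|_{L^2}=1$, and let $T$ be a large integer. Put $\Xi_0(s)=T^{-1/4}\eta(s/\sqrt T)\Psi_s$. Then
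\begin{equation}\label{eq-Xi}
 \Xi_T(s):=(\cB^T\Xi_0)(s)=T^{-1/4}(e^{\nu\partial^2}\eta)\Big(\frac{s-T}{\sqrt T}\Big)\Psi_s\,.
\end{equation}

\subsection{Histories and their amplitudes}

We identify $y\in\Z\times\Z^3$ with the unit cube in the variables $(s,X)$ centered at $y$, and call it a cell. A \emph{history} is a sequence of cells $y_n=(s_n,x_n)$, $0\leq n\leq T$. For a product set of histories $S=S_0\times\dots\times S_T$, define
\[
 \cM(S)=\1_{S_T}\cB\,\1_{S_{T-1}}\cdots\cB\,\1_{S_0}\,.
\]
By multilinearity, $\cM$ is additive under finite partitions of a product set into product sets.

Let $\eps=C_1\nu$, where the absolute constant $C_1$ is fixed in Lemma \ref{lm-CT}. The \emph{defect} of a pair of indices is
\[
 d(m,n)=\big|y_n-y_m-(n-m,0)\big|-\eps|n-m|\,.
\]
A large defect means that the particle moves faster than $\eps$, or that the time $s$ does not keep step with the index. For $m\leq n$,
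\begin{equation}\label{eq-defect}
 \begin{aligned}
 |x_n-x_m|&\leq\eps(n-m)+d(m,n)\,,\\
 s_n-s_m&\geq(1-\eps)(n-m)-d(m,n)\,.
 \end{aligned}
\end{equation}

We call $(\Gamma,G,g)$ \emph{admissible} if $\Gamma$ is a test wave whose $F$ is supported in the unit ball, $G$ and $g$ are smooth and integrable with bounded derivatives, and
\begin{equation}\label{eq-adm}
 \begin{gathered}
 |\Gamma(s,x)|\leq G(s)\leq g(s)\leq1\,,\qquad g(s')\leq(1+|s-s'|)^{3/2}g(s)\,,\\
 \int_Jg\leq|J|^{2/3}\quad\text{for every interval }J\,.
 \end{gathered}
\end{equation}
The triple $(0,0,0)$ is admissible. The next proposition contains all the estimates on amplitudes that we need. It is proved in Section \ref{sec-est}.

\begin{proposition}\label{prop-amp}
For each admissible triple there is a contraction $\widetilde\cB$ with the following properties. Let $\widetilde\cM(S)$ be defined like $\cM(S)$, with $\widetilde\cB$ in place of $\cB$.
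\begin{enumerate}
\item[(a)] For every product set $S$,
\[
 |\bra\Xi_T,\cM(S)\Xi_0\ket|\leq
 \exp\Big(\int(G+\eps g)+2\|F\|^2+4C_E\|\omega^{-1/2}F\|\Big)\|\widetilde\cM(S)\|\,.
\]
\item[(b)] Let $U(s,x)$ be smooth with bounded derivatives, with $0\leq U\leq\Gamma+G$ and $|\partial_sU|,|\nabla U|,|\Delta U|\leq\mu\leq1$. Then $\|e^U\widetilde\cB\|\leq e^{2\mu}$.
\item[(c)] Let $m<n$. Assume that one of $S_m$, $S_n$ is a single cell, and that $d(m,n)\geq d\geq100$ on $S$. Then
\[
 \|\1_{S_n}\widetilde\cB\,\1_{S_{n-1}}\cdots\widetilde\cB\,\1_{S_m}\|\leq e^{-d^{2/3}/5}\,.
\]
\end{enumerate}
\end{proposition}

\section{Multiscale classification of histories}\label{sec-multi}

We classify histories by asking questions about them. A typical question asks for the first index $m$ in a given range at which $y_m$ lies in a given set, which may depend on $m$ and on the previous answers. Another asks for the cell $y_m$, once it is known to lie in a finite set. The histories which give a specified sequence of answers form a product set, which we call an \emph{outcome}.

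\subsection{Inspection of a passage}

In analogy with \eqref{eq-passage0}, a \emph{passage of size $\ell$} is an interval of indices $[n,n']$ with
\[
 |x_{n'}-x_n|=\ell\,,\qquad n'-n\leq\tfrac3{10}\ell^2\,.
\]
Its \emph{time range} is the convex hull of $\{s_m:n\leq m\leq n'\}$. Put $\ell_0=\delta/\eps$, which is large when $\nu$ is small. A passage of size $\ell\geq\ell_0$, with $n$, $n'$, $y_n$, $y_{n'}$ known, is inspected as follows.

\begin{enumerate}
\item Ask for the first $m\in[n,n']$ with $d(n,m)\geq\delta^2\ell$. If there is one, declare the passage a \emph{jump} and stop. Otherwise all its cells lie within distance $\ell^2$ of $y_n$.

\item Put $n_0=n$. Ask successively for the first index $n_{i+1}\in(n_i,n']$ with $|x_{n_{i+1}}-x_{n_i}|\geq\delta\ell$, and for the cell at that index. If there is no such index, put $n_{i+1}=n'$. Continue until $n'$ is reached, but at most $\lceil\delta^{-2}\rceil+3$ times.

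\item For each $i$, ask for the first $m\in[n,n']$ with $d(n_i,m)\geq\delta^2\ell$. If there is one, declare the passage a jump and stop.

\item Suppose that three of the intervals $[n_i,n_j]$ are passages with sizes in $[\delta\ell,\ell/32]$ and with disjoint interiors. Choose such a triple by a fixed rule. Its first and last members are the \emph{children} of the passage. Inspect them in turn.

\item If there is no such triple, declare the passage an \emph{emission}.
\end{enumerate}

Jumps and emissions are the \emph{leaves} of the inspection. If $\ell\leq1/\eps$, then $d(n,n')\geq\frac7{10}\ell$, and the passage is a jump. So the recursion ends, and all sizes that occur are at least $\ell_0$.

If step (4) is reached, then $d(n_{i+1}-1,n_{i+1})<\delta^2\ell$, and so $|x_{n_{i+1}}-x_{n_i}|\leq2\delta\ell$. Fewer than $\delta^{-2}$ of the intervals $[n_i,n_{i+1}]$ are longer than $\frac3{10}\delta^2\ell^2$. Thus, if step (2) did not reach $n'$, a triple as in (4) exists. It follows that for an emission, the nodes and values
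\begin{equation}\label{eq-skel}
 t_i=(n_i-n)/\ell^2\,,\qquad\xi_i=(x_{n_i}-x_n)/\ell
\end{equation}
form a $\delta$-skeleton.

\begin{lemma}\label{lm-tree}
For an outcome of the inspection of a passage of size $\ell$, let $W=\sum_i\ell_i^\gamma$, where the $\ell_i$ are the sizes of the leaves. If $\nu$ is small, then:
\begin{enumerate}
\item[(a)] $\ell^\gamma\leq W\leq\ell^{1/5}$, and $\sum_{\rm outcomes}e^{-W}\leq e^{-\ell^\gamma/2}$.
\item[(b)] If the passage has children, the time range of the second lies above that of the first, at distance at least $\ell$.
\item[(c)] If the passage is an emission, then $s_{n'}-s_n\geq c\ell^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (a) by induction on the depth. The bounds on $W$ follow from $2(\delta\ell)^\gamma\geq\ell^\gamma$ and $2(\ell/32)^{1/5}=\ell^{1/5}$. Steps (1)--(3) have at most $\ell^C$ outcomes. Each contributes $e^{-\ell^\gamma}$ to the sum if the passage is a leaf, and at most $(e^{-(\delta\ell)^\gamma/2})^2$ otherwise. The total is at most $\ell^Ce^{-3\ell^\gamma/4}\leq e^{-\ell^\gamma/2}$, since $\ell\geq\ell_0$.

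For (b), let $[p,p']$ be the middle member of the triple. By \eqref{eq-defect} and step (3), $p'-p\geq(\delta-\delta^2)\ell/\eps$. For $m\leq p$ and $m'\geq p'$ in the passage, three applications of \eqref{eq-defect} give
\[
 s_{m'}-s_m\geq(1-\eps)(p'-p)-3\delta^2\ell\geq\ell\,.
\]
Part (c) follows from \eqref{eq-defect} and the bound $\tau\geq10^{-4}$ in Lemma \ref{lm-wit}.
\end{proof}

\subsection{Histories which travel far}

Let $R_0\geq40$ be a constant, and put
\[
 L=T^{1/3}\,,\quad R=\lceil R_0L\rceil\,,\quad
 Y_0=\{y:|y|\leq L^2\}\,,\quad Y_1=\{(s,x):|x|\geq3RL\}\,.
\]

\begin{lemma}\label{lm-top}
For large $T$, the histories with $y_0\in Y_0$ and $y_T\in Y_1$ can be partitioned into at most $T^{CR}$ product sets $S$, each of one of the following kinds.
\begin{enumerate}
\item[(i)] $|\bra\Xi_T,\cM(S)\Xi_0\ket|\leq\exp(-cL^{4/3})$.
\item[(ii)] There are at least $R/4$ passages with disjoint interiors, called roots, whose endpoints and end cells are constant on $S$. Their sizes lie in $[L,2L]$, and their time ranges are at mutual distance at least $L$.
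\end{enumerate}
\end{lemma}

\begin{proof}
We use Proposition \ref{prop-amp} (a) and (c) with the zero triple. Ask for $y_0$, and for the first $m$ with $|y_m|>T^2$. If there is one, then $d(0,m)\geq T$, and we are in case (i). Otherwise every cell lies in a set of cardinality $T^C$.

Put $n_0=0$. Ask successively for the first $n_{i+1}>n_i$ with $|x_{n_{i+1}}-x_{n_i}|\geq L$, and for its cell. Do so as long as such an index exists, but at most $R$ times. For each segment $[n_i,n_{i+1}]$, ask for the first index and the cell at which
\[
 d_i=\max_{n_i\leq m\leq n_{i+1}}\max\{d(n_i,m),d(m,n_{i+1})\}
\]
is attained. The end cells are known, so the answer again imposes a separate condition on each $y_m$. There are at most $T^{CR}$ outcomes.

Call a segment defective if $d_i\geq L/2$, and regular otherwise. Let $d_*$ be the sum of the $d_i$ over defective segments. If $d_*\geq RL/20$, we are in case (i), because the sum of $d_i^{2/3}$ over these segments is at least $d_*^{2/3}$.

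Assume that $d_*<RL/20$. Then at most $R/10$ segments are defective. The displacement in a segment is at most $L+d_i+1$. With fewer than $R$ segments, we would have $|x_T-x_0|\leq2RL$, which is excluded. So there are $R$ segments.

By \eqref{eq-defect}, a regular segment has $n_{i+1}-n_i\geq L/2\eps$ and $s_{n_{i+1}}-s_{n_i}\geq10L$. Its time range lies in $[s_{n_i}-\frac L2,s_{n_{i+1}}+\frac L2]$. A defective segment has $s_{n_{i+1}}-s_{n_i}\geq-d_i$.

Consider the lag $\max_{j\leq i}s_{n_j}-s_{n_i}$. It grows only across a defective segment, and then by at most $d_i$. A regular segment lowers it by at least $10L$, or to zero. Hence at most $d_*/10L+R/10$ regular segments start with a positive lag. Furthermore, at most $T/(\frac3{10}L^2)\leq R/10$ segments fail to be passages. Thus at least $R/2$ segments are regular passages starting with lag zero. Every second one of them is taken as a root.
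\end{proof}

\section{Proof that the tracer particle comes to rest}\label{sec-rest}

In each set of kind (ii), we inspect all the roots. Let $S$ be a nonempty outcome. Denote the sizes of all its leaves by $\ell_i$, and put $h_i=\ell_i^\gamma$ and $W=\sum_ih_i$. By Lemma \ref{lm-tree},
\begin{equation}\label{eq-W}
 W\geq\tfrac14R_0L^{1+\gamma}\,.
\end{equation}

\begin{proposition}\label{prop-out}
If $\nu$ is sufficiently small, $R_0$ is sufficiently large in terms of $C_E$, and $T$ is large, then $|\bra\Xi_T,\cM(S)\Xi_0\ket|\leq e^{-W}$.
\end{proposition}

\begin{proof}
For each emission $i$, let $(s^i,x^i)$ be its initial cell, and let $(\Gamma^i,G^i)\in\frG$ be a witness for its skeleton \eqref{eq-skel}. Define
\begin{gather*}
 \Gamma_i(s,x)=\frac{h_i}{\ell_i^2}\Gamma^i\Big(\frac{s-s^i}{\ell_i^2},\frac{x-x^i}{\ell_i}\Big)\,,\\
 G_i(s)=\frac{h_i}{\ell_i^2}G^i\Big(\frac{s-s^i}{\ell_i^2}\Big)\,,\qquad
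 g_i(s)=\frac{Ch_i}{\ell_i^2}\Big\bra\frac{s-s^i}{\ell_i^2}\Big\ket^{-3/2},
\end{gather*}
with $C$ such that $G_i\leq g_i$. The wave $\Gamma_i$ has the form \eqref{eq-wave} with
\[
 F_i(k)=h_i\ell_i\,F^i(\ell_ik)\,e^{-i(k\cdot x^i-s^i\omega)}\,.
\]
Let $\Gamma$, $G$, $g$, $F$ be the sums over all emissions. A superscript $\lambda\in\{2^p\ell_0:p\geq0\}$ restricts a sum to $\lambda\leq\ell_i<2\lambda$. Distinct leaves have disjoint time ranges. By Lemma \ref{lm-tree} (c), the times $s^i$ in the class $\lambda$ are therefore $c\lambda^2$-separated.

\medskip\noindent\emph{Step 1: Admissibility.}
The support of $F$ lies in $\{|k|\leq C/\ell_0\}$, and $g$ varies as slowly as \eqref{eq-adm} requires. By separation, $g^\lambda\leq C\lambda^{\gamma-2}$. So $g\leq C\ell_0^{\gamma-2}\leq1$. It remains to bound $\int_Jg$.

Let $|J|\geq\lambda^2$, and consider the emissions of class $\lambda$ with $s^i\in J$ which descend from one root. If there are at least two, their last common ancestor has size at most $|J|$, by Lemma \ref{lm-tree} (b). In every case, Lemma \ref{lm-tree} (a) bounds the sum of their $h_i$ by $C\min(|J|,L)^{1/5}$.

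At most $\min(R,1+|J|/L)$ roots contribute, and $R\leq L^{11/10}$ for large $T$. Since $\min(L^{13/10},|J|L^{-4/5})\leq|J|^{13/21}$, the measure $\sum^\lambda h_i\delta_{s^i}$ gives mass at most $C|J|^{13/21}$ to every translate of $J$. The function $g^\lambda$ is at most a constant times the convolution of this measure with a probability density. Hence $\int_Jg^\lambda\leq C|J|^{13/21}$.

The classes with $\lambda^2>|J|$ together contribute at most $C|J|^{\gamma/2}$. For $|J|\geq1$ and large $\ell_0$, we conclude that
\[
 \int_Jg\leq C\min\big(\ell_0^{\gamma-2}|J|\,,\,|J|^{13/21}\log(2+|J|)\big)\leq|J|^{2/3}\,.
\]
For $|J|\leq1$, use $g\leq1$.

\medskip\noindent\emph{Step 2: The cost of the weight.}
For $i,j$ in the class $\lambda$, and $a\in\{0,1\}$, the dispersive estimate gives
\[
 |\bra F_i,\omega^{-a}F_j\ket|\leq Ch_ih_j\lambda^{2a-1}\big\bra(s^i-s^j)/\lambda^2\big\ket^{-3/2}\,.
\]
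By separation, $\|\omega^{-a/2}F^\lambda\|^2\leq C\lambda^{\gamma+2a-1}W$. Summing the norms over $\ell_0\leq\lambda\leq2L$, and using \eqref{eq-W}, we obtain
\[
 \|F\|^2\leq C\ell_0^{\gamma-1}W\,,\qquad
 \|\omega^{-1/2}F\|\leq C(L^{1+\gamma}W)^{1/2}\leq CR_0^{-1/2}W\,.
\]
Also $\int g\leq CW$. For small $\nu$ and large $R_0$, Proposition \ref{prop-amp} (a) thus yields
\begin{equation}\label{eq-cost}
 |\bra\Xi_T,\cM(S)\Xi_0\ket|\leq\exp\Big(W+\sum_i\int G_i\Big)\|\widetilde\cM(S)\|\,.
\end{equation}

\medskip\noindent\emph{Step 3: The gain from the leaves.}
The leaves occupy disjoint sets of steps in the product $\widetilde\cM(S)$, and every factor is a contraction. By Proposition \ref{prop-amp} (c), the steps of a jump contribute a factor of at most $\exp(-\frac15(\delta^2\ell_i)^{2/3})\leq e^{-2h_i}$.

For an emission $[n,n']$, apply Proposition \ref{prop-amp} (b) with $U=\Gamma_i+G_i$ and $\mu=Ch_i\ell_i^{-3}$. This gives
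\[
 \|\1_{S_m}\widetilde\cB\|\leq\exp\Big(2\mu-\inf_{S_m}U\Big)\,,\qquad n<m\leq n'\,.
\]
By steps (1) and (2) of the inspection, if $(s,x)\in S_m$, then the rescaled point $((s-s^i)/\ell_i^2,(x-x^i)/\ell_i)$ is within distance $C(\eps+\ell_i^{-1})+3\delta$ of $(t,\xi(t))$, for every $t$ with $m-1<n+\ell_i^2t\leq m$. Here $\xi$ is the skeleton.

In the proof of Lemma \ref{lm-wit}, the set $\frG$ was chosen before $\delta$. We may therefore assume that $3\delta$ times the largest Lipschitz constant of $\Gamma^i+G^i$ is at most $\frac12$. By \eqref{eq-wit}, for small $\nu$,
\[
 \sum_{n<m\leq n'}\Big(\inf_{S_m}U-2\mu\Big)\geq
 h_i\Big(\int_0^\tau\big(\Gamma^i(t,\xi(t))+G^i(t)\big)dt-1\Big)\geq2h_i+\int G_i\,.
\]
Altogether $\|\widetilde\cM(S)\|\leq\exp(-2W-\sum_i\int G_i)$. With \eqref{eq-cost}, this proves the claim.
\end{proof}

All smallness conditions on $\nu$ involve only universal constants. The mass and the form factor enter only through $R_0$ and the lower bound on $T$.

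\begin{proof}[Proof of Theorem \ref{thm-main}]
We sum over the outcomes. By Lemma \ref{lm-top}, Proposition \ref{prop-out}, and Lemma \ref{lm-tree} (a) applied to each root,
\begin{equation}\label{eq-sum}
 |\bra\Xi_T,\1_{Y_1}\cB^T\1_{Y_0}\Xi_0\ket|\leq T^{CR}\big(e^{-cL^{4/3}}+e^{-RL^\gamma/8}\big)\longrightarrow0\,.
\end{equation}
For a real function $\vartheta$ which is bounded together with its derivatives,
\begin{equation}\label{eq-Ehr}
 \frac d{ds}\bra\Psi_s,\vartheta(X)\Psi_s\ket=\Re\bra\nabla\vartheta(X)\Psi_s,\dot X\Psi_s\ket\,,\qquad\|\dot X\Psi_s\|\leq\nu\,.
\end{equation}
So the expectation of a smooth cutoff on the length scale $L^2=T^{2/3}$ changes by $O(T^{-1/6})$ during a time $O(\sqrt T)$. In particular $\|(1-\1_{Y_0})\Xi_0\|\to0$. Together with \eqref{eq-sum}, this gives $\|\1_{Y_1}\Xi_T\|\to0$.

By \eqref{eq-Xi}, and by \eqref{eq-Ehr} once more, it follows that
\[
 \sup_{T\leq t\leq T+1}\|\1(|X|\geq7RL)\Psi_t\|\longrightarrow0\,.
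\]
This is \eqref{eq-main}.

For \eqref{eq-vel}, apply \eqref{eq-Ehr} on $[0,t]$ to a function $\vartheta$ which equals $X_j$ for $|X|\leq C_*t^{2/3}$, and which satisfies $|\vartheta|\leq CC_*t^{2/3}$ and $|\nabla\vartheta|\leq C$. We obtain
\[
 \Big|\int_0^t\bra\Psi_s,\dot X_j\Psi_s\ket ds\Big|\leq CC_*t^{2/3}+C\int_0^t\|\1(|X|\geq C_*s^{2/3})\Psi_s\|ds=o(t)\,.\qedhere
\]
\end{proof}

\section{Proof of the estimates on amplitudes}\label{sec-est}

We now prove Proposition \ref{prop-amp}. Fix an admissible triple, and put
\[
 f=\frac F{2i\,\overline v}\,,\qquad f_s=e^{-is\omega}f\,,\qquad\phi_s=\phi(f_s)\,.
\]
By \eqref{eq-norm}, $|f|\leq|F|$. The canonical commutation relations give
\begin{equation}\label{eq-Heis}
 \partial_s\phi_s+i[H,\phi_s]=\partial_s\phi_s+i[K,\phi_s]=\Gamma(s,X)\,.
\end{equation}

\subsection{Exponential moments of the field}

\begin{lemma}\label{lm-mom}
For $\lambda,s\in\R$,
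\[
 \log\|e^{\lambda\phi_s}\Psi_s\|\leq\lambda^2\|f\|^2+2|\lambda|C_E\|\omega^{-1/2}f\|
 +|\lambda|\min\Big(\int_{-\infty}^sG\,,\int_s^\infty G\Big)\,.
\]
\end{lemma}

\begin{proof}
We use asymptotic fields, compare \cite{fgsch}. The derivative of $e^{isH}a(f_s)e^{-isH}$ is $-ie^{isH}\bra f_s,v_X\ket e^{-isH}$, which has norm $O(\bra s\ket^{-3/2})$. So there is a limit $a_+(f)$ as $s\to\infty$, and the difference tends to zero in norm. The corresponding Weyl operators converge as well. Hence $a_+(f)$ and its adjoint satisfy the canonical commutation relation in Weyl form.

Since $e^{itH}a_+(f)e^{-itH}=a_+(e^{it\omega}f)$ and $\omega\geq0$, the operator $a_+(f)$ lowers the energy. It therefore preserves $\operatorname{Ran}\1(H\leq E)$. Its norm on this subspace is at most $C_E\|\omega^{-1/2}f\|$. With $\phi_+=a_+(f)+a_+(f)^*$, normal ordering gives
\[
 \|e^{\lambda\phi_+}\Psi\|=e^{\lambda^2\|f\|^2}\|e^{2\lambda a_+(f)}\Psi\|
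 \leq\exp\big(\lambda^2\|f\|^2+2|\lambda|C_E\|\omega^{-1/2}f\|\big)\,.
\]

Let $u_p(x)=\exp(2\lambda p\tanh(x/p))$. Then $|u_p'|\leq2|\lambda|u_p$ and $u_p(x)\leq1+e^{2\lambda x}$. As $\Gamma(s,X)$ commutes with $\phi_s$, \eqref{eq-Heis} implies
\[
 \Big|\frac d{ds}\bra\Psi_s,u_p(\phi_s)\Psi_s\ket\Big|\leq2|\lambda|G(s)\bra\Psi_s,u_p(\phi_s)\Psi_s\ket\,.
\]
Integrate from $s$ to $\infty$, and let $p\to\infty$. This gives the bound with $\int_s^\infty G$. The limit $s\to-\infty$ gives the other one.
\end{proof}

\subsection{Conjugation of the generator}

After conjugation with $e^{isK}$, which commutes with functions of $(s,X)$, the operator $j(A)$ is convolution in $s$ with a distribution $\varkappa$. Convolution with $s\varkappa(s)$ is bounded, since $j'$ is bounded. By the choice of $j''$,
\begin{equation}\label{eq-kernel}
 |s^2\varkappa(s)|\leq Ce^{-|s|^{3/4}}\,.
\end{equation}
Let $\Theta(s,x)$ be bounded together with its derivatives. A Taylor expansion of the factor $e^{\zeta(\Theta(s)-\Theta(s'))}-1$ in $s-s'$ shows that $e^{\zeta\Theta}j(A)e^{-\zeta\Theta}-j(A)$ is bounded, and entire in $\zeta\in\C$.

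Now take $\Theta(s,x)=\int_0^s\Gamma(s',x)ds'$. Let $\cL_\zeta$ be the operator with form domain $\cQ$ and form
\begin{align*}
 l_\zeta(\Phi',\Phi)={}&\bra\Phi',(i\cD+\zeta\Gamma)\Phi\ket
 +\nu\bra(\cD+i\bar\zeta\Gamma)\Phi',(\cD-i\zeta\Gamma)\Phi\ket\\
 &+\nu\bra\Phi',e^{-\zeta\Theta}j(A)e^{\zeta\Theta}\Phi\ket\,.
\end{align*}
This form differs from \eqref{eq-form} by an infinitesimally form bounded term. So $\cL_\zeta$ is an entire family of type (B), and $e^{-\cL_\zeta}$ is entire \cite[Ch.~VII, \S4, and Ch.~IX, \S2]{kato}.

For imaginary $\zeta$, the unitary operator $e^{\zeta\phi_s}$ preserves $\cC$. By \eqref{eq-Heis},
\[
 e^{-\zeta\phi_s}\cD e^{\zeta\phi_s}=\cD-i\zeta\Gamma\,,\qquad
 e^{-\zeta\phi_s}Ae^{\zeta\phi_s}=A+i\zeta\Gamma=e^{-\zeta\Theta}Ae^{\zeta\Theta}\,.
\]
Thus $\cL_\zeta=e^{-\zeta\phi_s}\cL e^{\zeta\phi_s}$. Define $\cM_\zeta(S)$ with $e^{-\cL_\zeta}$ in place of $\cB$. Since $\phi_s$ commutes with the projections onto cells,
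\begin{equation}\label{eq-conj}
 \bra\Xi_T,\cM(S)\Xi_0\ket=\bra e^{\bar\zeta\phi_s}\Xi_T,\cM_\zeta(S)e^{-\zeta\phi_s}\Xi_0\ket\,.
\end{equation}
By Lemma \ref{lm-mom}, the right side is entire. Hence \eqref{eq-conj} holds at $\zeta=1$. We set
\[
 \chi_0(s)=-\int_{-\infty}^s(G+\eps g)\,,\qquad\widetilde\cB=e^{\chi_0}e^{-\cL_1}e^{-\chi_0}\,.
\]

\begin{lemma}\label{lm-CT}
There is an absolute constant $C_1$ such that the following holds for small $\nu$, with $\eps=C_1\nu$. Let $0\leq\mu\leq1$. Let $\chi_1(t,s,x)$ be real and bounded together with its derivatives, and assume that
\[
 |\partial_s\chi_1|,|\nabla\chi_1|\leq\mu\,,\qquad|\Delta\chi_1|\leq4\mu\,,\qquad
 |\chi_1(t,s,x)-\chi_1(t,s',x)|\leq2|s-s'|^{2/3}\,.
\]
Then for every $\Phi$ and $t>0$, the vector $u=e^{\chi_0+\chi_1}e^{-t\cL_1}\Phi$ satisfies
\[
 \frac12\frac d{dt}\|u\|^2\leq\Big\bra u,\Big((\partial_t+\partial_s)\chi_1-\Gamma-G+\frac{\eps\mu}2\Big)u\Big\ket\,.
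\]
\end{lemma}

\begin{proof}
All constants in this proof are absolute, provided that $\eps\leq1$. Write $\chi=\chi_0+\chi_1$. Then $e^\chi(\cD-i\Gamma)e^{-\chi}=\cD'-iB$, with the symmetric operators
\[
 \cD'=\cD-\frac{|\nabla\chi_1|^2}{2M}\,,\qquad
 B=\Gamma+G+\eps g-\partial_s\chi_1-\tfrac12\big(\nabla\chi_1\cdot\dot X+\dot X\cdot\nabla\chi_1\big)\,.
\]
Put $Y=\|\cD'u\|^2+\|j(A)^{1/2}u\|^2$. From $H_p=\cD+A$ we get $\|H_p^{1/2}u\|^2\leq Y+(E+3)\|u\|^2$, first on $\cC$ and then on $\cQ$. By \eqref{eq-norm},
\begin{equation}\label{eq-kin}
 \|\dot Xu\|^2\leq2\nu^3Y+2\nu^2\|u\|^2\,.
\end{equation}
This bound, and the boundedness of $[j(A),e^{\pm\chi}]$, show that $e^{\pm\chi}$ preserves $\cQ$. For $t>0$ we therefore have
\[
 \frac12\frac d{dt}\|u\|^2=\bra u,\partial_t\chi_1u\ket-\Re l_1(e^\chi u,e^{-\chi}u)\,.
\]
With $\Theta'=\chi-\Theta$,
\begin{align*}
 \Re l_1(e^\chi u,e^{-\chi}u)={}&\bra u,Bu\ket+\nu\|\cD'u\|^2-\nu\|Bu\|^2\\
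 &+\nu\Re\bra u,e^{\Theta'}j(A)e^{-\Theta'}u\ket\,.
\end{align*}

The operator $\Re(e^{\Theta'}j(A)e^{-\Theta'})-j(A)$ has the kernel
\[
 \varkappa(s-s')\big(\cosh(\Theta'(s)-\Theta'(s'))-1\big)\,.
\]
We have $|\partial_s(\chi_0-\Theta)|\leq3g$. So \eqref{eq-adm} gives, with $a=|s-s'|$,
\[
 |\Theta'(s)-\Theta'(s')|\leq\min\big(5a^{2/3}\,,\,3a(1+a)^{3/2}(g(s)+\mu)\big)\,.
\]
We use $\cosh x-1\leq x^2e^{|x|}$, the bound \eqref{eq-kernel}, the inequality $\frac23<\frac34$, and the symmetry of the modulus of the kernel. This yields
\[
 \Re\bra u,e^{\Theta'}j(A)e^{-\Theta'}u\ket\geq\|j(A)^{1/2}u\|^2-C\bra u,(g^2+\mu^2)u\ket\,.
\]

By \eqref{eq-kin}, the last term of $B$ has an expectation of modulus at most
\[
 \mu\|\dot Xu\|\|u\|\leq\mu\nu\|u\|^2+\frac\mu{4\nu}\|\dot Xu\|^2\leq2\mu\nu\|u\|^2+\nu^2Y\,.
\]
Also $\|Bu\|^2\leq C\bra u,(g^2+\mu^2)u\ket+C\nu^3Y$. For small $\nu$, the errors containing $Y$ are absorbed by $\nu Y$. Since $g,\mu\leq1$, we arrive at
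\[
 \Re l_1(e^\chi u,e^{-\chi}u)\geq\big\bra u,\big(\Gamma+G+\eps g-\partial_s\chi_1-C\nu(g+\mu)\big)u\big\ket\,.
\]
The choice $C_1=2C$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop-amp}}

Lemma \ref{lm-CT} with $\chi_1=0$ shows that $\widetilde\cB$ is a contraction, because $\Gamma+G\geq0$.

(a) We have $\cM_1(S)=e^{-\chi_0}\widetilde\cM(S)e^{\chi_0}$. Put $\Lambda=\|F\|^2+2C_E\|\omega^{-1/2}F\|$. The two alternatives in Lemma \ref{lm-mom} give
\[
 \|e^{\chi_0-\phi_s}\Xi_0\|\leq e^\Lambda\,,\qquad
 \|e^{\phi_s-\chi_0}\Xi_T\|\leq e^{\Lambda+\int(G+\eps g)}\,.
\]
Insert these bounds in \eqref{eq-conj} at $\zeta=1$.

(b) Apply Lemma \ref{lm-CT} for $0\leq t\leq1$ with $\chi_1=tU$. The H\"older condition holds because $0\leq U\leq2$ and $\mu\leq1$. Moreover $(\partial_t+\partial_s)\chi_1-\Gamma-G\leq\mu$, so the growth rate is at most $2\mu$.

(c) Put $D=d+\eps(n-m)$ and $\mu=D^{-1/3}$. Suppose first that $S_m=\{y_m\}$. For $m\leq t\leq n$, take
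\[
 \chi_1(t,s,x)=\mu D\tanh\frac{\bra(s,x)-y_m-(t-m,0)\ket}D\,.
\]
Then $(\partial_t+\partial_s)\chi_1=0$. The hypotheses of Lemma \ref{lm-CT} hold, since $\min(\mu a,\mu^{-2})\leq a^{2/3}$.

The projections commute with the weight. Hence the weighted norm grows by a factor of at most $e^{\eps\mu(n-m)/2}\leq e^{\mu D/2}$ between the indices $m$ and $n$. On $S_m$ we have $\chi_1(m,\cdot)\leq\sqrt2\,\mu$. On $S_n$ we have $\chi_1(n,\cdot)\geq\mu(D\tanh1-1)$. As $\tanh1>0.76$ and $D\geq100$, the norm in question is at most
\[
 e^{-\mu(0.26D-2.5)}\leq e^{-D^{2/3}/5}\leq e^{-d^{2/3}/5}\,.
\]
If $S_n$ is the single cell, center the weight at $y_n+(t-n,0)$ and reverse its sign. \qed

\end{document}
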